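\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\BD}{\mathbb D}\newcommand{\BE}{\mathbb E}\newcommand{\BF}{\mathbb F}
\newcommand{\BV}{\mathbb V}\newcommand{\BW}{\mathbb W}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}\newcommand{\CJ}{\mathcal J}\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}\newcommand{\CN}{\mathcal N}
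\newcommand{\CO}{\mathcal O}\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}
\newcommand{\CY}{\mathcal Y}\newcommand{\CZ}{\mathcal Z}
\newcommand{\bu}{\mathbf u}\newcommand{\bw}{\mathbf w}\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}\newcommand{\sX}{\mathsf X}
\newcommand{\rr}{{\langle r\rangle}}\newcommand{\tP}{\widetilde P}
\newcommand{\Dotimes}{\otimes^{\mathbb L}}
\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\Spec}{Spec}
\newcommand{\U}{\mathrm U}

\title[Kudla--Rapoport conjecture for lattices of arbitrary type]{Kudla--Rapoport conjecture for unramified hermitian lattices of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

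\begin{document}

\begin{abstract}
We prove a Kudla--Rapoport formula, with all correction terms in closed form, on the unramified unitary Rapoport--Zink space attached to an arbitrary integral hermitian lattice, in every residue characteristic. For vertex lattices and odd $p$ this is a theorem of Y.~Luo. The other lattices give non-parahoric levels of unbounded depth. The coefficients are expressed by Hall polynomials evaluated at $-q$. We also define weighted special divisors for which the formula holds for every Schwartz function, with no correction term. The proofs are local.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Kudla's arithmetic Siegel--Weil formula \cite{Kud} predicts that intersection numbers of special divisors on integral models of Shimura varieties are Fourier coefficients of the central derivative of an Eisenstein series. For unitary groups, Kudla and Rapoport \cite{KR11,KR14} reduced the nonsingular terms at a good inert prime to an identity on a Rapoport--Zink space. C.~Li and W.~Zhang \cite{LZ} proved this identity, together with a variant for almost self-dual lattices.

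When the lattice is not self-dual, the derivative of the local density has to be corrected, and finding the correction is part of the problem. For vertex lattices a formula was proposed by Cho \cite{Cho} and Cho--He--Zhang \cite{CHZ}. Luo \cite{Luo} proved it for odd $p$ by a global argument. See \cite{HSY,HLSY} for the Kr\"amer model. More recently, Cho--He--Lee--Zhang \cite{CHLZ} conjectured a formula at Iwahori level and proved it in dimension two, and Howard \cite{How26} considered the spherical Hecke algebra. He--Zhang--Zhu \cite{HZZ} treated weighted cycles for GSpin groups at almost self-dual level.

In this paper we remove the vertex hypothesis from Luo's theorem, as well as the hypothesis $p\neq2$, and we evaluate all the correction terms. We then show that a different integral extension of the special divisors satisfies the uncorrected formula, at a cofinal family of levels.

\subsection{The Kudla--Rapoport conjecture}\label{sec:main}
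Let $p$ be any prime. Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, where $F_0$ has uniformizer $\varpi$ and residue field $\BF_q$. Let $V$ and $\BV$ be the two hermitian spaces of dimension $n\ge1$, in either order. An integral lattice has a basis with moment matrix $T_\lambda=\mathrm{diag}(\varpi^{\lambda_1},\dots,\varpi^{\lambda_n})$ for a unique partition $\lambda$, called its \emph{type}. The vertex lattices are those of type $(1^h)$.

Fix an integral lattice $L\subset V$ of type $\lambda$, with dual $L^\sharp$ and stabilizer $K_\lambda\subset\U(V)$. Consider the Rapoport--Zink space of signature $(n-1,1)$ with polarizations of degree $[L^\sharp:L]$. Let $\CN_\lambda$ be the flat closure of the part of its generic fiber on which the Tate module is isometric to $L$ (\S\ref{sec:RZ}). For $\lambda=(1^h)$ this is the space $\CN_n^{[h]}$ of \cite{Luo}, since the latter is flat. Each nonzero $u\in\BV$ defines Cartier divisors $\CZ(u)$ and $\CY(u)$ on $\CN_\lambda$.

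For a weight vector $\bw\in\{\CZ,\CY\}^n$ and a basis $\bu$ of $\BV$, put $(\phi_i,D_i)=(\one_L,\CZ(u_i))$ if $w_i=\CZ$, and $(\phi_i,D_i)=(\one_{L^\sharp},\CY(u_i))$ if $w_i=\CY$. Set
\[
\phi^\lambda_\bw=\phi_1\otimes\dots\otimes\phi_n,\qquad
\Int(\bu,\phi^\lambda_\bw)=\chi(\CN_\lambda,\CO_{D_1}\Dotimes\cdots\Dotimes\CO_{D_n}).
\]
If $|\nu|\not\equiv|\lambda|\bmod 2$, the lattices of type $\nu$ lie in $\BV$, and $\phi^\nu_\bw\in\CS(\BV^n)$ is defined in the same way.

The analytic side uses Kudla's weighted local density $\alpha_T(r,\phi)$ (\S\ref{sec:density}). It is a polynomial in $\sX=q^{-2r}$, and $\alpha'_T(0,\phi)$ denotes $-d/d\sX$ of it at $\sX=1$. The Haar measures on $\U(V)$ and $\U(\BV)$ are normalized by
\begin{equation}\label{eq:haar}
\alpha_{(\bx,\bx)}(0,\phi)=\int\phi(g\bx)\,dg\qquad\text{for every basis }\bx.
\end{equation}

\begin{definition}\label{def:beta}
Let $g^\lambda_{\nu\kappa}$ be the Hall polynomial \cite[Ch.~II]{Mac}. It vanishes unless $\nu,\kappa\subset\lambda$ and $|\lambda|=|\nu|+|\kappa|$. Write $\ell(\kappa)$ for the number of nonzero parts of $\kappa$, and $b(\bw)$ for the number of entries $\CY$ in $\bw$. For $|\lambda|-|\nu|$ odd put
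\[
c_{\nu\lambda}=\sum_\kappa g^\lambda_{\nu\kappa}(-q)\prod_{i=1}^{\ell(\kappa)-1}\bigl(1-(-q)^i\bigr).
\]
If moreover $\nu\subset\lambda$, put
\[
\beta^\lambda_\nu=q^{-n(|\lambda|-|\nu|)}\,c_{\nu\lambda}\prod_{i=n-\ell(\lambda)+1}^{n-\ell(\nu)}\bigl(1-(-q)^{-i}\bigr)^{-1},
\qquad
\beta^\lambda_{\bw,\nu}=\bigl(-q^{|\lambda|-|\nu|}\bigr)^{b(\bw)}\beta^\lambda_\nu .
\]
\end{definition}

\begin{theorem}\label{thm:A}
For every type $\lambda$, every weight vector $\bw$, and every basis $\bu$ of $\BV$ with moment matrix $T$,
\[
\Int(\bu,\phi^\lambda_\bw)=\frac1{\vol(K_\lambda)}\Bigl(\alpha'_T(0,\phi^\lambda_\bw)-\sum_{\substack{\nu\subset\lambda\\|\lambda|-|\nu|\text{ odd}}}\beta^\lambda_{\bw,\nu}\,\alpha_T(0,\phi^\nu_\bw)\Bigr).
\]
\end{theorem}

For $\bw=\CZ^n$ the intersection number vanishes unless the lattice $M$ spanned by $\bu$ is integral. It then depends only on the type $\mu$ of $M$, and we denote it by $\Int_\lambda(\mu)$. Thus $\Int_0$ is the original intersection number of Kudla and Rapoport.

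\begin{theorem}\label{thm:B}
For an integral lattice $M\subset\BV$ of type $\mu$,
\[
\Int_\lambda(\mu)=\sum_{M\subset M'\subset M'^\sharp}c_{\lambda,\,\mathrm{type}(M')}=\sum_\kappa g^\mu_{\lambda\kappa}(-q)\,\Int_0(\kappa).
\]
In particular $\Int_\lambda(\mu)=0$ unless $\lambda\subset\mu$.
\end{theorem}

\begin{example}
For $\lambda=0$ there is no correction, and we recover the theorem of \cite{LZ}. For $\lambda=(1^h)$ only the types $\nu=(1^t)$ with $t<h$ occur, and
\[
c_{\nu\lambda}=\binom ht_{-q}\ \prod_{i=1}^{h-t-1}\bigl(1-(-q)^i\bigr).
\]
Since $\Int_\lambda(\nu)=0$ for these $\nu$, the $\beta^\lambda_\nu$ solve the triangular system that defines the constants in \cite{Luo}. So Theorem~\ref{thm:A} contains the main theorem of that paper.
\end{example}

\begin{example}
Let $n=2$ and $\lambda=(2)$, a non-split Cartan level. The only correction term has $\nu=(1)$, with coefficient $(-q)^{b(\bw)}q^{-2}$. One finds $\Int_\lambda(3,0)=1$ and $\Int_\lambda(2,1)=-q$.
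\end{example}

\subsection{The arithmetic Siegel--Weil formula for weighted cycles}\label{sec:weighted}
Let $V^-$ be $V$ with the negative form, and write $x\mapsto x^-$ for the identity map $V\to V^-$. The lattice
\begin{equation}\label{eq:glue}
\Lambda=\{x+y^-: x,y\in L^\sharp,\ x-y\in L\}\subset V\perp V^-
\end{equation}
is self-dual. In the hyperspecial Rapoport--Zink space of rank $2n$, let $\CN(L)$ be the flat closure of the locus where $L^-$ lifts and sits in the Tate module as it does in $\Lambda$. The level of $\CN(L)$ is
\[
K(L)=\ker\bigl(K_\lambda\to\mathrm{Aut}(L^\sharp/L)\bigr).
\]
For $0\ne u\in\BV$ and $\gamma\in L^\sharp/L$, let $\CZ(u,\gamma)$ be the restriction of the divisor $\CZ(u+\gamma^-)$ to $\CN(L)$. Its generic fiber is the special divisor weighted by $\one_{\gamma+L}$. The idea of defining weighted divisors through a larger self-dual lattice comes from the orthogonal case \cite{AGHM,HZZ}.

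\begin{theorem}\label{thm:C}
For every integral lattice $L\subset V$, all $\gamma_1,\dots,\gamma_n\in L^\sharp/L$, and every basis $\bu$ of $\BV$ with moment matrix $T$,
\[
\chi\bigl(\CN(L),\CO_{\CZ(u_1,\gamma_1)}\Dotimes\cdots\Dotimes\CO_{\CZ(u_n,\gamma_n)}\bigr)=\frac{\alpha'_T(0,\one_{\gamma_1+L}\otimes\dots\otimes\one_{\gamma_n+L})}{\vol(K(L))}.
\]
\end{theorem}

The groups $K(L)$ form a basis of neighborhoods of the identity. Every $\phi\in\CS(V^n)$ is a linear combination of the functions in the theorem once $L$ is small enough. Thus $\alpha'_T(0,\phi)$ is a normalized intersection number for every $\phi$. For almost self-dual lattices, compare \cite[\S10]{LZ} and \cite{HZZ}.

\subsection{Proof strategy}
Fix $n-1$ of the vectors, and view $\vol(K)\Int-\alpha'$ as a function of the remaining one. We show that the Fourier transform exchanges the $\CZ$-version and the $\CY$-version of this function (Theorem~\ref{thm:modularity}). The use of such a \emph{local modularity}, together with an uncertainty principle, is due to Li--Zhang \cite{LZ}. The duality between $\CZ$ and $\CY$ was used by Z.~Zhang \cite{ZZ} and Luo \cite{Luo}. For vertical curves at vertex level it is \cite[Conjecture~8.2]{ZZ}. We prove it for any vertical curve by computing a Chern number, so we need neither a regular model nor a description of the reduced locus.

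An extremal argument then shows that $\vol(K_\lambda)\Int-\alpha'$ is a finite combination of the densities $\alpha_T(0,\phi^\nu_\bw)$. As in \cite{HSY,CHZ}, we find the coefficients from empty intersections. The $\CY$-cycles exclude $|\nu|>|\lambda|$, and the $\CZ$-cycles determine the terms with $|\nu|<|\lambda|$. Hironaka's spherical functions evaluate the result. For Theorem~\ref{thm:C}, the extremal argument leads to a Fourier eigenfunction on a finite module, which must vanish for a parity reason.

\subsection{Open problems}
Theorem~\ref{thm:A} concerns the divisors attached to one lattice and its dual. We do not determine the corrections for divisors attached to $n$ unrelated lattices, and we do not address the conjecture of \cite{CHLZ}. Theorem~\ref{thm:C} shows that the normalized intersection numbers of weighted divisors are compatible with shrinking $L$. We expect this for the divisors themselves, but do not prove it. Global applications are not pursued here.

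\subsection{The structure of the paper}
Part~\ref{part:1} sets up the geometric side (\S\ref{sec:geom}) and the analytic side (\S\ref{sec:ana}). Part~\ref{part:2} computes intersections with vertical and horizontal curves (\S\ref{sec:curves}), proves local modularity (\S\ref{sec:mod}), and deduces the three theorems (\S\ref{sec:proof}).

\subsection{Notation and conventions}
We write $O=O_F$, $\breve O$ for the ring of integers of the completed maximal unramified extension, and $\BF$ for its residue field. Valuations satisfy $\val(\varpi)=1$. Every hermitian lattice $M$ has an orthogonal basis, also for $p=2$. The valuations of the norms of its vectors are the \emph{invariants} of $M$, and $\val(M)$ is their sum. The parity of $\val(M)$ and the rank determine the ambient space.

Fix an unramified character $\psi$ of $F_0$. On a hermitian space we use the self-dual measure and the Fourier transform with kernel $\psi(\tr_{F/F_0}(x,y))$. Thus $\vol(M)=q^{-\val(M)}$ and $\widehat{\one}_M=\vol(M)\one_{M^\sharp}$. We give $O_{F_0}$ and $\Herm_n(O)$ volume one. On a hermitian line, the map $x\mapsto(x,x)$ pushes $dx$ forward to $(1+q^{-1})\,dt$ on its image.

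\part{Local theory}\label{part:1}

\section{Rapoport--Zink spaces and special cycles}\label{sec:geom}

\subsection{Strict modules}
We use relative Dieudonn\'e theory, duality and Grothendieck--Messing theory for strict formal $O_{F_0}$-modules; see \cite{Fal} and \cite[Appendix~B]{Far}. All divided powers that occur are topologically nilpotent, so $p=2$ is allowed.

Let $\CE$ be the Lubin--Tate module of $F$ over $\breve O$, with a principal polarization. It has signature $(1,0)$. Let $\BE$ be its special fiber, and let $\overline\CE$ be $\CE$ with the conjugate action. For a module $X$ with $O$-action, let $D_1(X)$ be the summand of the de Rham homology on which $O$ acts through conjugation. The Hodge filtration of $\CE$ is $D_1(\CE)$, and we fix a generator of it.

If $X$ has signature $(m-1,1)$, then so has $X^\vee$ with the conjugate of the dual action, and $\CL_X=D_1(X)/\Fil_1(X)$ is a line bundle. Suppose $X$ is defined over $R$, and $J\subset R$ has square zero. An $O$-linear homomorphism $u:\CE\to X$ over $R/J$ induces a map $D_1(\CE)\to\CL_X$ over $R$. This is an element of $J\CL_X$, the \emph{obstruction}. It vanishes if and only if $u$ lifts to $R$.

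\subsection{Rapoport--Zink space}\label{sec:RZ}
We treat $\CN_\lambda$ and $\CN(L)$ together. Fix a hermitian space $V'$, possibly zero, and an integral lattice $\Lambda\subset V\perp V'$. Put
\[
\BW=\BV\perp V',\qquad m=\dim\BW,\qquad L'=\Lambda\cap V',\qquad K=\{g\in\U(V):g\Lambda=\Lambda\}.
\]
The isogeny class $\BW\otimes\BE$ has a quasi-polarization given by the hermitian form. Let $\CM$ classify modules $X$ with $O$-action of signature $(m-1,1)$, with a polarization $\lambda_X$ of degree $[\Lambda^\sharp:\Lambda]$, and with an $O$-linear quasi-isogeny $\rho$ to $\BW\otimes\BE$ modulo $\varpi$ that preserves the polarizations. This is a formal scheme, locally formally of finite type over $\breve O$ \cite[2.9, 2.16]{RZ}.

For $u\in\BW$, let $\CZ(u)$ and $\CY(u)$ be the closed loci where $u$ lifts to a homomorphism $\CE\to X$ and $\CE\to X^\vee$, respectively. Comparing polarizations shows that for a lattice $M\subset\BW$,
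\begin{equation}\label{eq:degree}
\deg(M\otimes\BE\dashrightarrow X)=q^{\val(M)-\val(\Lambda)},\qquad
\deg(M\otimes\BE\dashrightarrow X^\vee)=q^{\val(M)+\val(\Lambda)}.
\end{equation}

Let $\Spf A$ be an open subset of $\bigcap_{u\in L'}\CZ(u)$. On $\Spec A[1/p]$, the Tate module $T(X)=\Hom_O(T_p\CE,T_pX)$ is a lisse sheaf of hermitian lattices with a map from $L'$, and $T(X^\vee)=T(X)^\sharp$. The locus where $L'\to T(X)$ is geometrically isomorphic to $L'\to\Lambda$ is open and closed. The images of the rings $A$ in the corresponding direct factors of $A[1/p]$ glue to a closed formal subscheme $\CN\subset\CM$, flat over $\breve O$.

For $V'=0$ and $\Lambda=L$ this is $\CN_\lambda$. For the lattice \eqref{eq:glue} it is $\CN(L)$. From now on $\CZ(u)$ and $\CY(u)$ denote the restrictions to $\CN$.

\subsection{Special cycles}
Let $u_1,\dots,u_j\in\BW$ be linearly independent modulo $V'$, with weights $w_i$. Put $(\Lambda_i,D_i)=(\Lambda,\CZ(u_i))$ or $(\Lambda^\sharp,\CY(u_i))$ according to $w_i$.

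\begin{lemma}\label{lem:cartier}
\begin{enumerate}
\item The generic fiber of $D_1\cap\dots\cap D_j$ is smooth of dimension $n-1-j$, and is empty if $j=n$. In particular $\CN$ has dimension $n$.
\item For $u\notin V'$, the locus $\CZ(u)$ is a Cartier divisor with normal bundle $\CL_X$. Likewise $\CY(u)$ is a Cartier divisor with normal bundle $\CL_{X^\vee}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At a point of the generic fiber with residue field $E$, the framing identifies $D_1(X)\otimes E$ with $\BW\otimes_FE$. The hyperplane $\Fil_1$ determines the rest of the Hodge filtration through the polarization. By Grothendieck--Messing theory, as in the proof that the period map is \'etale \cite[5.17]{RZ}, deforming the point over an Artin $E$-algebra amounts to deforming this hyperplane. A homomorphism $u$ deforms exactly when it stays in the hyperplane. So $L'$ and the $u_i$ impose $m-n+j$ independent linear conditions on $\mathbb P^{m-1}$.

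(2) Let $I$ be the ideal of $\CZ(u)$. The obstruction is a map $\CL_X^{-1}\to I/I^2$. It is surjective because $u$ lifts over its zero locus. So $I$ is locally principal. A generator is a nonzerodivisor, by flatness and (1). The same argument applies to $X^\vee$.
\end{proof}

Call $\bu^\flat=(u_1,\dots,u_{n-1})$ \emph{nondegenerate} if the hyperplane $U=V'+\sum_{i<n}Fu_i$ of $\BW$ is nondegenerate. In that case we write
\begin{equation}\label{eq:split}
U=V^\flat\perp V',\qquad \BV=V^\flat\perp\BV_1,\qquad V\simeq V^\flat\perp V_1,
\end{equation}
where $\BV_1$ and $V_1$ are the two hermitian lines, and we fix the last isometry. The decomposition $\BW=U\perp\BV_1$ gives a lift $(U\otimes\CE)\times\overline\CE$ of the framing object up to isogeny. Its rational Tate module is $U\perp V_1$. Indeed, generators of $T(\overline\CE)$ and of $\Hom_O(\BE,\overline\BE)$ have norms whose valuations differ by one. Each lattice $\Gamma\subset U\perp V_1$ defines an isogenous framed module $X_\Gamma$ with $T(X_\Gamma)=\Gamma$, over the integers of a finite extension of $\breve O[1/p]$.

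\begin{lemma}\label{lem:support}
Let $\bu^\flat$ be nondegenerate and put $S=D_1\cap\dots\cap D_{n-1}$.
\begin{enumerate}
\item The geometric points of the generic fiber of $S$ are the $X_\Gamma$ for $\Gamma$ in the finite set
\[
\Sigma=\{g\Lambda: g\in\U(V)/K,\ u_i\in g\Lambda_i\text{ for all }i<n\}.
\]
\item $S\otimes\BF$ is a proper scheme over $\BF$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) At such a point $\Fil_1$ is spanned by $U$. Hence the framing lifts to a quasi-isogeny with $(U\otimes\CE)\times\overline\CE$, and $X=X_\Gamma$ for a unique $\Gamma$. The conditions defining $S$ can be read on Tate modules. The set $\Sigma$ is finite because $\U(V_1)$ is compact.

(2) Compare \cite[\S\S2.10, 5.1]{LZ}. Some fixed lattice $U_0\subset U$ consists of homomorphisms $\CE\to X$ over $S$. At a geometric point, the Dieudonn\'e lattice of $X$ contains that of $U_0\otimes\BE$ and projects into that of $U_0^\sharp\otimes\BE$. Up to bounded index it is therefore the sum of the former and a Dieudonn\'e lattice in the isocrystal of $\BE$. This second summand is determined by its volume, which is bounded by \eqref{eq:degree}. So $\rho$ and $\rho^{-1}$ have bounded denominators, and $S_{\rm red}$ is proper \cite[Ch.~2]{RZ}.

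If $S\otimes\BF$ were not a scheme, there would be a map $\Spf\BF[[s]]\to S$ that does not factor through $S_{\rm red}$. Over $\BF((s))$, the module $X$ is isogenous to the product of $\BE^{m-1}$ and a one-dimensional module of relative height two with $O$-action. So it is isoclinic. An isoclinic $p$-divisible group over $\BF[[s]]$ is isogenous to a constant one \cite{OZ}. By rigidity, $\rho$ is then defined over $\Spec\BF[[s]]$. Hence the map factors through the reduced locus, a contradiction.
\end{proof}

Let $\bu=(u_1,\dots,u_n)$ be a basis of $\BW$ modulo $V'$. Then $D_1\cap\dots\cap D_n$ has empty generic fiber. It lies in a locus $S$ as above, defined by a sufficiently small nondegenerate tuple. So it is a proper scheme, and we may define
\[
\Int_\bw(\bu)=\chi(\CN,\CO_{D_1}\Dotimes\cdots\Dotimes\CO_{D_n}).
\]

\begin{lemma}\label{lem:linear}
The function $\Int_\bw$ is locally constant. For $\bw=\CZ^n$ it depends only on the lattice $L'+\sum Ou_i$.
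\end{lemma}
\begin{proof}
We follow Howard \cite{How19}. Multiplying $u_j$ by a unit, or adding an element of $L'$ to it, does not change $D_j$. Now replace $u_j$ by $u_j+cu_i$. Here $c\in O$ if $w_i=w_j$, and otherwise $c$ is so small that $c\lambda_X^{-1}$ is a homomorphism. The subscheme $Y=D_i\cap D_j$ does not change. By Lemma~\ref{lem:cartier}(2), the homology sheaves of $\CO_{D_i}\Dotimes\CO_{D_j}$ are $\CO_Y$ and $\mathrm{Ann}_{\CO_{D_i}}(I_Y)\otimes\CL^{-1}$, where $\CL$ is $\CL_X$ or $\CL_{X^\vee}$ according to $w_j$. So they do not change, and neither does $\Int_\bw$. Both assertions follow by composing these operations.
\end{proof}

For a lattice $\Gamma\subset U\perp V_1$ and $u\in\BW\setminus U$, let $m_\Gamma(u)$ be the valuation of the ideal defining the locus where $u$ is a homomorphism $\CE\to X_\Gamma$.

\begin{proposition}\label{prop:decomp}
Fix a nondegenerate $\bu^\flat$ and its weights. There are finitely many smooth projective connected curves $C\to\CN_{\rm red}$ and integers $n_C$ such that, for all $u\in\BW\setminus U$,
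\[
\Int_\bw(\bu^\flat,u)=\begin{cases}
\sum_{\Gamma\in\Sigma}m_\Gamma(u)+\sum_Cn_C\deg\CO(\CZ(u))|_C&\text{if }w_n=\CZ,\\[2pt]
\sum_{\Gamma\in\Sigma}m_{\Gamma^\sharp}(u)+\sum_Cn_C\deg\CO(\CY(u))|_C&\text{if }w_n=\CY.
\end{cases}
\]
\end{proposition}
\begin{proof}
Let $\CK$ be the Koszul complex of the canonical section of $\mathcal V=\bigoplus_{i<n}\CO(D_i)$, and let $I$ be the ideal of $S$. We first show that the class of $\CK$ in the Grothendieck group $G_0(S)$ is represented by sheaves with support of dimension at most one.

The subcomplexes $I^{a-\bullet}\CK_\bullet$ are the graded pieces of the Koszul complex of the Rees algebra, so they are acyclic for large $a$. Hence $\CK$ has the same class as the Koszul complex of the graded $\mathrm{Sym}(\mathcal V^\vee|_S)$-module $\CG=\bigoplus I^a/I^{a+1}$. This class is additive in $\CG$.

By Lemma~\ref{lem:support}, the flat part of $S$ is finite over $\breve O$. The quotient of $\CG$ by its $\varpi$-torsion contributes a class supported there. The torsion of $\CG$ has a finite filtration by coherent sheaves on the total space of $\mathcal V$ over the scheme $S\otimes\BF$. Their supports lie in the normal cone of $S$, so they have dimension at most $n$. The Koszul class is their derived restriction to the zero section. This is a sequence of $n-1$ restrictions to Cartier divisors, each of which lowers the dimension filtration by one. The claim follows.

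After normalizing the curves that occur, the class of $\CK$ is a combination of closed points, smooth projective curves, and the rings of integers at the points of the generic fiber of $S$. The last have multiplicity one by Lemma~\ref{lem:cartier}(1). Now apply $\chi(-\Dotimes\CO_{D_n})$, which kills closed points.
\end{proof}

\section{Weighted local density functions}\label{sec:ana}

\subsection{Weighted local density function}\label{sec:density}
Let $V_{r,r}$ be the split space of dimension $2r$, with a self-dual lattice $L_{r,r}$. Put $V^\rr=V\perp V_{r,r}$, and $\phi^\rr=\phi\otimes\one_{L_{r,r}^n}$ for $\phi\in\CS(V^n)$. For nonsingular $T$, let $\alpha_T(r,\phi)$ be the density at $T$ of the push-forward of $\phi^\rr d\bx$ under $\bx\mapsto(\bx,\bx)$. By Fourier inversion this is the function of \cite[Appendix]{Kud} and \cite{Luo}.

\begin{lemma}\label{lem:poly}
The function $\alpha_T(r,\phi)$ is locally constant in $T$, uniformly in $r$. For $\theta\in\CS(\Herm_n(F))$, the integral $\int\alpha_T(r,\phi)\theta(T)\,dT$ is a polynomial in $\sX=q^{-2r}$. In particular so is $\alpha_T(r,\phi)$.
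\end{lemma}
\begin{proof}
The functions $\phi^\rr$ are invariant under a fixed open subgroup of $\GL_n(O)$, whose orbits on nonsingular matrices are open. The Fourier transform of the push-forward measure at $B\in\Herm_n(F)$ is $\sX^{\delta(B)}$ times its value for $r=0$. Here $\delta(B)$ is the length of $(BO^n+O^n)/O^n$, which is bounded on the support of $\widehat\theta$.
\end{proof}

\subsection{A generating series}
Put $\tau=-q^{-1}$ and $(\tau)_k=\prod_{i=1}^k(1-\tau^i)$. For a partition $\mu$ put $\|\mu\|=\sum(i-1)\mu_i$ and $\tP_\mu=\tau^{\|\mu\|}P_\mu$, where $P_\mu$ is the Hall--Littlewood function with parameter $\tau$. Let $p_j$ be the power sums. By \cite[III.3 and III.7, Example~2]{Mac},
\begin{equation}\label{eq:hall}
\tP_\nu\tP_\kappa=\sum_\mu g^\mu_{\nu\kappa}(-q)\tP_\mu,\qquad
p_j=\sum_{|\kappa|=j}\ \prod_{i=1}^{\ell(\kappa)-1}\bigl(1-(-q)^i\bigr)\,\tP_\kappa .
\end{equation}
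Thus $c_{\nu\mu}$ is the coefficient of $\tP_\mu$ in $p_{|\mu|-|\nu|}\tP_\nu$.

We need two results of Hironaka \cite{Hir98,Hir99}. The first is the formula for the density of a lattice in itself. If $\mu$ has $m_i$ parts equal to $i$, with $m_0=n-\ell(\mu)$, it reads
\begin{equation}\label{eq:volK}
\vol(K_\mu)=q^{2\|\mu\|-(n-1)|\mu|}\prod_{i\ge0}(\tau)_{m_i}.
\end{equation}
The second is the formula for spherical functions. For $S\in\Herm_k(F)$, let $d_i$ be the valuation of its $i$-th leading principal minor, with $d_0=0$. Put $z^S=\prod_iz_i^{d_i-d_{i-1}}$. If $S$ has type $\mu$ and $0<|z_1|\le\dots\le|z_k|$, then for the Haar probability measure
\begin{equation}\label{eq:spherical}
\int_{\GL_k(O)}z^{{}^t\bar gSg}\,dg=\frac{(P_\mu\Pi_k)(\tau^{k-1}z_1,\dots,\tau z_{k-1},z_k)}{(P_\mu\Pi_k)(\tau^{k-1},\dots,\tau,1)},\qquad
\Pi_k(x)=\prod_{i<j}\frac{x_j+\tau x_i}{x_j+x_i}.
\end{equation}

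For $L$ of type $\lambda$ and variables $x=(x_1,\dots,x_n)$, define
\[
A_\lambda(\sX)=\frac1{\vol(K_\lambda)}\sum_{\ell(\mu)\le n}\alpha_{T_\mu}(r,\one_{L^n})\,\tP_\mu(x).
\]
Let $A'_\lambda$ be the part of $-\frac{d}{d\sX}A_\lambda|_{\sX=1}$ in degrees $\not\equiv|\lambda|\bmod2$.

\begin{proposition}\label{prop:series}
Put $Z=\prod_i(1-x_i^2)^{-1}$. Then $A_\lambda(1)=Z\tP_\lambda$, and
\[
A'_\lambda=Z\Bigl(\tP_\lambda\sum_{j\text{ odd}}p_j+\sum_{\substack{\nu\subset\lambda\\|\lambda|-|\nu|\text{ odd}}}\beta^\lambda_\nu\,\frac{\vol(K_\nu)}{\vol(K_\lambda)}\,\tP_\nu\Bigr).
\]
\end{proposition}
\begin{proof}
Following \cite{Hir98}, we compute $\int z^{(\bx,\bx)}d\bx$ over $\bx\in(L\oplus L_{r,r})^n$ in two ways, for $0<|z_1|\le\dots\le|z_n|\le1$. We ignore factors independent of $z$, and put $x_i=q^{-1}\tau^{n-i}z_i$.

First integrate over $T=(\bx,\bx)$. By \eqref{eq:haar}, the set of matrices of type $\mu$ has volume proportional to $q^{-n|\mu|}/\vol(K_\mu)$. Moreover
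\[
P_\mu(\tau^{n-1},\dots,1)=\tau^{\|\mu\|}(\tau)_n\Big/\prod_{i\ge0}(\tau)_{m_i}
\]
by \cite[III.2, Example~1]{Mac}. So by \eqref{eq:volK} and \eqref{eq:spherical}, the integral is $\Pi_n(x)A_\lambda(\sX)$.

Next put $k=n+2r$, and write $\bx=g\binom a0$ with $g\in\GL_k(O)$ and $a$ upper triangular. The valuations of the $a_{ii}$ are independent and geometrically distributed, with ratios $q^{-2(k-i+1)}$. The integral is therefore $\prod_i(1-\sX^2x_i^2)^{-1}$ times the value of \eqref{eq:spherical} at $(z_1,\dots,z_n,1,\dots,1)$. Up to a common scalar, the arguments of $P_\lambda\Pi_k$ there are $(\sX x,-\tau^{2r},\dots,-\tau)$. For fixed $i\le n$, the factors of $\Pi_k$ with $j>n$ telescope to $(1-\sX x_i)/(1-x_i)$. Comparing homogeneous parts, we obtain
\begin{equation}\label{eq:gen}
A_\lambda(\sX)=c(\sX)\,\frac{\tP_\lambda(\sX x,-\tau,\dots,-\tau^{2r})}{\prod_i(1-x_i)(1+\sX x_i)}
\end{equation}
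for a scalar $c(\sX)$.

The arguments of $\tP_\lambda$ in \eqref{eq:gen} have power sums $\sX^jp_j(x)+q^{-j}(1-\sX^j)/(1-\tau^j)$. Clearing the denominator and taking the part of degree $|\lambda|$ shows that $c$ is a Laurent polynomial. By \eqref{eq:haar}, the coefficient of $\tP_\mu$ in $A_\lambda(1)$ counts the overlattices of type $\lambda$ of a lattice of type $\mu$. So $c(1)=1$, and the first formula follows.

Now differentiate \eqref{eq:gen}. The factor $c(\sX)$ and the scaling of $x$ contribute only in degrees $\equiv|\lambda|$. The denominator contributes $Z\tP_\lambda$ times the odd part of $\sum x_i/(1+x_i)$, which is $\sum_{j\text{ odd}}p_j$. The additional variables contribute
\[
Z\sum_{j\text{ odd}}q^{-j}\,\frac j{1-\tau^j}\,\frac{\partial\tP_\lambda}{\partial p_j}.
\]
The operator $\frac j{1-\tau^j}\partial/\partial p_j$ is adjoint to multiplication by $p_j$ for the scalar product of \cite[III.4]{Mac}. For this scalar product the $P_\nu$ are orthogonal, with $\langle P_\nu,P_\nu\rangle=\prod_{i\ge1}(\tau)_{m_i}^{-1}$. The coefficient of $Z\tP_\nu$ is thus
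\[
q^{|\nu|-|\lambda|}\,c_{\nu\lambda}\,\langle\tP_\lambda,\tP_\lambda\rangle/\langle\tP_\nu,\tP_\nu\rangle .
\]
This is the asserted coefficient, because $\vol(K_\nu)\langle\tP_\nu,\tP_\nu\rangle=q^{-(n-1)|\nu|}(\tau)_{n-\ell(\nu)}$ by \eqref{eq:volK}.
\end{proof}

\part{Proof of the Kudla--Rapoport conjecture}\label{part:2}

\section{Local intersection numbers}\label{sec:curves}

\subsection{A finite Fourier transform}
Let $C$ be a smooth projective connected curve over $\BF$. Put $Q=q^2$, and let $H$ be a finite-dimensional $\BF_Q$-vector space. Write $\sigma$ for the $Q$-Frobenius on $H\otimes\CO_C$. Let $\CB\subset\CA$ be subbundles of $H\otimes\CO_C$ of ranks $d$ and $d+1$. Assume that the Frobenius pull-back $\sigma\CB$ also lies in $\CA$.

For $u\in H$, let $z(u)$ be the length of the subscheme $\{u\in\CB\}$ of $C$. If this subscheme is all of $C$, put $z(u)=\deg(\CA/\CB)$ instead. For $\xi\in H^*$, let $z^*(\xi)$ be the length of $\{\xi|_\CA=0\}$. If this is all of $C$, put $z^*(\xi)=-\deg(\CA/\sigma\CB)$ instead.

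\begin{lemma}\label{lem:finite}
For a nontrivial character $\psi_0$ of $\BF_Q$, we have $\sum_{u\in H}\psi_0(\xi(u))z(u)=-Q^dz^*(\xi)$.
\end{lemma}
\begin{proof}
Consider the bundle of lines in $\CB\oplus\CO_C$, with coordinates $(v:w)$, and the section $w^{Q-1}v-\sigma v$ of $\CA(Q)$ on it. This section has no zero with $w=0$, and its zero scheme is $\coprod_u\{u\in\CB\}$. A component equal to $C$ has excess bundle $\CA/\CB$. Since $c_1(\CO(1))^{d+1}=-\deg\CB$, we get
\begin{equation}\label{eq:sum}
\sum_{u\in H}z(u)=\deg c_{d+1}(\CA(Q))=Q^d(\deg\CA-Q\deg\CB).
\end{equation}

Suppose $\xi|_\CB=0$. Then $z$ is supported on $\ker\xi$, so the sum in the lemma is \eqref{eq:sum}. If also $\xi|_\CA=0$, we are done. Otherwise $\CB=\sigma\CB=\ker(\xi|_\CA)$, so again $\deg(\CA/\sigma\CB)=-z^*(\xi)$.

Suppose $\xi|_\CB\ne0$. Let $H',\CB',\CA'$ be the kernels of $\xi$ on $H,\CB,\CA$, and let $z'$ be the function on $H'$ attached to them. Let $D_\CA\le D_\CB$ be the zero divisors of $\xi$ on $\CA$ and on $\CB$. Then $\deg\CA'=\deg\CA+\deg D_\CA$, and similarly for $\CB$. We claim that for $u\in H'$,
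\begin{equation}\label{eq:zz}
z(u)-z'(u)=\sum_{c\in C,\ u\in\CB_c}\mathrm{mult}_c(D_\CB-D_\CA).
\end{equation}

This is clear if $u$ lies in $\CB$ everywhere. Otherwise take $c$ with $u\in\CB_c$, and a local parameter $s$ at $c$. Write $\CB=\CB'\oplus\CO e$ and $\CA=\CA'\oplus\CO e'$, with $\xi(e)=s^b$ and $\xi(e')=s^a$. For $v=v'+xe$ we have
\[
v-\sigma v=f+s^{b-a}x\bigl(1-(s^bx)^{Q-1}\bigr)e',\qquad f\in\CA'.
\]
The factor in parentheses is a unit at the point $(c,u)$ of the total space of $\CB$. The multiplicity of the zero at this point is therefore that of $(f,x)$ plus $b-a$ times that of $(f,s)$. The first is the contribution of $c$ to $z'(u)$. If $b>a$, the second is one, because $f=v-\sigma v$ on the fiber $s=0$. This proves \eqref{eq:zz}.

At a point with $b>a$ we have $\CB_c=\CA'_c=\sigma\CB_c$. So $\CB_c$ contains exactly $Q^d$ elements of $H'$. Summing \eqref{eq:zz} and applying \eqref{eq:sum} to $z'$ gives
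\[
Q\sum_{u\in H'}z(u)-\sum_{u\in H}z(u)=-(Q-1)Q^d\deg D_\CA .
\]
Since $z$ is $\BF_Q^\times$-invariant, the left side is $Q-1$ times the sum in the lemma.
\end{proof}

\subsection{Local intersection: vertical curves}

\begin{proposition}\label{prop:vertical}
Let $C\to\CN_{\rm red}$ be a smooth projective connected curve. Then $u\mapsto\deg\CO(\CZ(u))|_C$ extends to a Schwartz function on $\BW$. Its Fourier transform is $u\mapsto-\vol(\Lambda)\deg\CO(\CY(u))|_C$.
\end{proposition}
\begin{proof}
\emph{Step 1: the Dieudonn\'e lattices.} At a geometric point of $C$, let $\BD_0\oplus\BD_1$ be the covariant relative Dieudonn\'e module of $X$, with Verschiebung $\mathsf V$. The space $\BD_1[1/p]$ is a scalar extension of $\BW$, on which $\sigma=\varpi\mathsf V^{-2}$ acts by the $Q$-Frobenius of the scalars. Put $A=\BD_1$ and $B=\mathsf V\BD_0$. By the signature condition, both $B$ and $\sigma B$ have colength one in $A$. An element $u\in\BW$ is a homomorphism at this point exactly when $u\in B$.

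At the geometric generic point, $A^+=\sum_{i\ge0}\sigma^iA$ is the scalar extension of a lattice $M\subset\BW$. We claim that $\varpi A^+\subset B$.

Suppose $j$ is minimal with $\varpi\sigma^jA\not\subset A$. Then $\varpi\sigma^jA\subset\sigma A$. As $(A+\sigma A)/A$ has length at most one, it follows that $\sigma A\subset A+\varpi A^+$. Thus $A+\varpi A^+$ is $\sigma$-stable, and $A=A^+$ by Nakayama's lemma. This is a contradiction. Hence $\varpi A^+\subset A\cap\sigma^{-1}A$. This intersection is $B$ unless $A=A^+$, in which case the claim is obvious.

Consequently $\varpi M\otimes\BE\to X\to M\otimes\BE$ are isogenies at the generic point, and hence over $C$.

\emph{Step 2: the $\CZ$-divisors.} Put $H=M/\varpi M$. Let $\CB\subset\CA\subset H\otimes\CO_C$ be the images of $\Fil_1(X)\subset D_1(X)$ under the second isogeny. At each point these are the images of $B\subset A$. By \eqref{eq:degree} their ranks $d$ and $d+1$ are constant, with
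\[
\vol(\Lambda)=q^{2d+1}\vol(\varpi M).
\]
So they are subbundles, $\sigma\CB\subset\CA$, and $\CL_X\simeq\CA/\CB$.

If $u\notin M$, then $\CZ(u)$ misses $C$. If $u\in M$, the pull-back of $\CZ(u)$ is contained in $\{u\in\CB\}$ and has the same points. On the first infinitesimal neighborhood of this pull-back, $u$ is a section of $\CA$, and its class in $\CA/\CB$ is the obstruction. By Nakayama's lemma the two subschemes are equal. With Lemma~\ref{lem:cartier}(2), we get $\deg\CO(\CZ(u))|_C=\one_M(u)z(u)$.

\emph{Step 3: the $\CY$-divisors.} Apply Step 2 to the dual isogenies $M^\sharp\otimes\BE\to X^\vee\to\varpi^{-1}M^\sharp\otimes\BE$. An element $\xi\in\varpi^{-1}M^\sharp$ defines the linear form $\varpi(\cdot,\xi)$ on $H$. Let $B^*\subset A^*$ be the lattices of Step 1 for $X^\vee$. Duality pairs $\BD_0(X^\vee)$ with $\BD_1(X)$, and $\BD_1(X^\vee)$ with $\BD_0(X)$. So $\mathsf V^{-1}B^*$ is dual to $A$, and $\mathsf V^{-1}A^*$ is dual to $\sigma B$. As $\mathsf V^{-1}$ is semilinear for the $q$-Frobenius, the $q$-Frobenius pull-backs of the two subbundles attached to $X^\vee$ are $\CA^\perp\subset(\sigma\CB)^\perp$. Hence
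\[
q\deg\CO(\CY(\xi))|_C=\one_{\varpi^{-1}M^\sharp}(\xi)\,z^*(\xi).
\]
By Lemma~\ref{lem:finite}, the Fourier transform of $\one_Mz$ is $-q^{2d}\vol(\varpi M)\one_{\varpi^{-1}M^\sharp}z^*$. The proposition follows.
\end{proof}

\subsection{Local intersection: horizontal curves}
We use the notation \eqref{eq:split}. For a lattice $\Gamma\subset U\perp V_1$, define $k(\Gamma)$ by $(\Gamma\cap V_1,\Gamma)=\varpi^{k(\Gamma)}O$. Duality exchanges intersection with $V_1$ and projection to $V_1$, so $k(\Gamma^\sharp)=-k(\Gamma)$. For $u=v+y$ with $v\in U$ and $0\ne y\in\BV_1$, put
\[
I_l(u)=q^l\vol\{x\in V_1: v+x\in\Gamma,\ (x,x)\equiv(y,y)\bmod\varpi^l\}.
\]
The two norms have valuations of opposite parity. So the congruence means that both valuations are at least $l$.

\begin{proposition}\label{prop:horizontal}
We have $(1+q^{-1})\,m_\Gamma(u)=\sum_{l\ge k(\Gamma)}I_l(u)$.
\end{proposition}
\begin{proof}
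Write $\Gamma\cap V_1=Oe$ and $a=\val(e,e)$. Let $\varpi^{-s}Oe$ be the projection of $\Gamma$ to $V_1$, so that $k(\Gamma)=a-s$. For $0\le j\le s$, let $\Gamma_j\subset\Gamma$ be the preimage of $\varpi^{-j}Oe$.

We have $X_{\Gamma_0}=((\Gamma\cap U)\otimes\CE)\times\overline\CE$. By Gross \cite[Proposition~3.3]{Gro},
\[
m_{\Gamma_0}(u)=\one_{\Gamma\cap U}(v)\max\Bigl(0,\frac{\val(y,y)-a+1}2\Bigr).
\]
For $l\ge a$, the term $I_l(u)$ vanishes unless $v\in\Gamma\cap U$ and $l\le\val(y,y)$. In that range it equals $1$ and $q^{-1}$ alternately. Thus $(1+q^{-1})m_{\Gamma_0}=\sum_{l\ge a}I_l$.

Now let $s\ge1$. We can write $\Gamma\cap U=\Gamma'\oplus Oe_1$ in such a way that $\Gamma_j=\Gamma_0+O\varpi^{-j}(e_1+e)$. Then, as modules with $O$-action,
\[
X_{\Gamma_j}\simeq(\Gamma'\otimes\CE)\times(O\otimes_{O_{F_0}}G_j).
\]
Here $G_0=\CE$, and $G_j$ is the quasi-canonical lift with Tate module $O+\varpi^{-j}O_{F_0}$. The $O$-linear maps $\CE\to O\otimes G_j$ are the $O_{F_0}$-linear maps $G_0\to G_j$. We recall the standard computation of their lifting loci; compare \cite{ARGOS,KR11}.

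Let $O_D$ be the endomorphism ring of the special fiber of $G_0$, with uniformizer $\Pi$. It corresponds to $Oe_1\oplus Oe'$, where $e'\in\BV_1$ has norm of valuation $a+1$. The isogeny $G_0\to G_j$ has degree $q^j$. So the homomorphisms from $\BE$ to the special fiber of $X_{\Gamma_j}$ form the lattice
\[
H_j=\Gamma'\oplus\Pi^{-j}O_D=\Gamma'\oplus\varpi^{-\lfloor j/2\rfloor}Oe_1\oplus\varpi^{-\lceil j/2\rceil}Oe'.
\]

Put $\epsilon_j=q^{1-j}/(q+1)$. For $j\ge1$ the modulus of $G_j$ has valuation $\epsilon_j$ \cite[Proposition~5.3]{Gro}. Moreover $G_{j-1}\to G_j$ acts on Lie algebras with valuation $\epsilon_j$. Indeed, the Newton polygon of $[\varpi]$ shows that the $q-1$ nonzero points of its kernel have valuation $\epsilon_j/(q-1)$. For $j\ge2$ this uses that the canonical subgroup of $G_{j-1}$ is the kernel of $G_{j-1}\to G_{j-2}$, which follows by induction.

An element $u\in H_j\setminus H_{j-1}$ gives an isomorphism between the special fibers of $G_0$ and $G_j$. Since $G_0$ is defined over $\breve O$, we get $m_{\Gamma_j}(u)=\epsilon_j$. If $u\in H_{j-1}$, then $c=m_{\Gamma_{j-1}}(u)>\epsilon_j$ by induction. Work modulo elements of valuation $2c$. The obstruction for $X_{\Gamma_{j-1}}$ has valuation $c$, so the obstruction for $X_{\Gamma_j}$ has valuation $c+\epsilon_j<2c$. Thus $m_{\Gamma_j}(u)=c+\epsilon_j$. Altogether
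\[
m_\Gamma=m_{\Gamma_0}+\sum_{j=1}^s\epsilon_j\one_{H_j}.
\]
Directly from the definition, $I_{a-j}=q^{-j}\one_{H_j}=(1+q^{-1})\epsilon_j\one_{H_j}$ for $1\le j\le s$. This completes the proof.
\end{proof}

\section{Local modularity}\label{sec:mod}

\subsection{The difference function}
Let $\bu$ be a basis of $\BW$ modulo $V'$. Write $u_i=\bar u_i+u'_i$ with $\bar u_i\in\BV$ and $u_i'\in V'$. Put $\phi_i(x)=\one_{\Lambda_i}(x+u_i')$ for $x\in V$, and define
\[
\Delta_\bw(\bu)=\vol(K)\Int_\bw(\bu)-\alpha'_{(\bar\bu,\bar\bu)}(0,\phi_1\otimes\dots\otimes\phi_n).
\]
The density is invariant under the operations in the proof of Lemma~\ref{lem:linear}. So that lemma holds for $\Delta_\bw$ too. Both terms of $\Delta_{\CZ^n}(\bu)$ vanish unless $L'+\sum Ou_i$ is integral.

\begin{theorem}\label{thm:modularity}
Fix a nondegenerate $\bu^\flat$ and its weights. Let $\Delta_\CZ$ and $\Delta_\CY$ be the functions $u\mapsto\Delta_\bw(\bu^\flat,u)$ for $w_n=\CZ$ and $w_n=\CY$. Then both lie in $L^2(\BW)$, and
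\[
\widehat\Delta_\CZ=-\vol(\Lambda)\,\Delta_\CY .
\]
\end{theorem}

By symmetry, the same statement holds in each of the $n$ variables.

\subsection{Weil representation}
Use the decomposition \eqref{eq:split}. For a hermitian space $Y$ and $\varphi\in\CS(U\perp Y)$, put
\[
\Phi_\varphi(v,b)=\int_Y\varphi(v+y)\psi(b(y,y))\,dy\qquad(v\in U,\ b\in F_0).
\]
Define a unitary operator on $L^2(U\times F_0)$ by
\[
\CJ\Phi(v,b)=(-1)^{\val\det V_1}(-q)^{\val b}\,\widehat\Phi(v,-1/b),
\]
where the Fourier transform is taken in $v$. The principal value of $\int_Y\psi(b(y,y))\,dy$ is $(-1)^{\val\det Y}(-q)^{\dim Y\cdot\val b}$. Completing the square therefore gives Weil's formula
\begin{equation}\label{eq:weil}
\Phi_{\widehat\varphi}=\sX^{-\val b}\CJ\Phi_\varphi\quad\text{if }Y=V_1\perp V_{r,r},\qquad\quad
\Phi_{\widehat\varphi}=-\CJ\Phi_\varphi\quad\text{if }Y=\BV_1 .
\end{equation}

For $Y=\BV_1$, the map $\varphi\mapsto\Phi_\varphi$ is bounded on $L^2(\BW)$. Its adjoint is
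\[
\CR\Phi(v+y)=\lim_{l\to\infty}\int_{\val b\ge-l}\Phi(v,b)\psi(-b(y,y))\,db .
\]
Taking adjoints in \eqref{eq:weil} and using unitarity, we obtain
\begin{equation}\label{eq:RJ}
\widehat{\CR\Phi}=-\CR\CJ\Phi .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:modularity}}
Write $\Phi_\Gamma$ for $\Phi_{\one_\Gamma}$, and put $c_K=\vol(K)/(1+q^{-1})$. Consider the following equation for a pair of functions in $L^2(U\times F_0)$:
\begin{equation}\label{eq:inhom}
\vol(\Lambda)\Psi_\CY=\CJ\Psi_\CZ+c_K\val(b)\sum_{\Gamma\in\Sigma}\CJ\Phi_\Gamma .
\end{equation}
We construct two solutions. The image under $\CR$ of the first is the horizontal part of $\vol(K)\Int$, and that of the second is $\alpha'$.

\emph{The horizontal solution.} Put $e_k(b)=\max(k,-\val b)-k/2$ and $\Theta_\Gamma=-e_{k(\Gamma)}\Phi_\Gamma$. This function is square integrable, because $\Phi_\Gamma=O(|b|^{-1})$. We have $e_k(-1/b)=e_{-k}(b)+\val b$. So \eqref{eq:weil} with $r=0$ gives
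\[
\vol(\Gamma)\Theta_{\Gamma^\sharp}=\CJ\Theta_\Gamma+\val(b)\CJ\Phi_\Gamma .
\]
Hence the pair $\bigl(c_K\sum_\Sigma\Theta_\Gamma,\ c_K\sum_\Sigma\Theta_{\Gamma^\sharp}\bigr)$ solves \eqref{eq:inhom}. The integral of $\Phi_\Gamma(v,b)\psi(-b(y,y))$ over $\val b\ge-l$ is $I_l(v+y)$, which vanishes for large $l$. Partial summation and Proposition~\ref{prop:horizontal} give
\[
\CR\Theta_\Gamma=\sum_{l\ge k(\Gamma)}I_l=(1+q^{-1})\,m_\Gamma .
\]

\emph{The analytic solution.} Let $v=v^\flat+v'\in U$ and $t\in F_0^\times$. Let $T$ be the moment matrix of $(\bar\bu^\flat,v^\flat+y)$, where $y$ is a vector of norm $t$ orthogonal to $V^\flat$. Put $\phi^\flat=\phi_1\otimes\dots\otimes\phi_{n-1}$. For $w=w_n$ define
\[
a_w(v,t;r)=\alpha_T\bigl(r,\phi^\flat\otimes\one_{\Lambda_n}(\cdot+v')\bigr),\qquad
\Xi_w(v,b;r)=\int a_w(v,t;r)\psi(bt)\,dt .
\]
By Fubini's theorem, there is an invariant measure on the space of isometric embeddings $\iota:V^\flat\to V^\rr$, independent of $v$, $b$ and $w$, such that
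\begin{equation}\label{eq:fubini}
\Xi_w(v,b;r)=\int\phi^{\flat\rr}(\iota\bar\bu^\flat)\int_{\iota(V^\flat)^\perp}\one_{\Lambda_n\oplus L_{r,r}}(\iota v^\flat+v'+y)\,\psi(b(y,y))\,dy\,d\iota .
\end{equation}
The outer integrand has compact support, and $\iota(V^\flat)^\perp\simeq V_1\perp V_{r,r}$. So \eqref{eq:weil} gives
\begin{equation}\label{eq:FE}
\vol(\Lambda)\,\Xi_\CY=\sX^{-\val b}\CJ\Xi_\CZ .
\end{equation}
For $r=0$, the normalization \eqref{eq:haar} gives $\Xi_\CZ=c_K\sum_\Sigma\Phi_\Gamma$.

We check that \eqref{eq:FE} may be differentiated. On the support of the integrand in \eqref{eq:fubini}, all inner products are bounded independently of $r$. The integrand is also invariant under translating $v$ by a lattice independent of $r$. So, for $b$ in a fixed ball, the functions $\Xi_w(\cdot,\cdot;r)$ lie in one finite-dimensional space of Schwartz functions.

Furthermore, $\psi(b(v^\flat,v^\flat))\Xi_w$ is the integral of $\alpha_T\psi(bT_{nn})$ over $T_{nn}$. It is locally constant in the other entries of $T$, uniformly in $r$. This follows from the translation invariance just noted and the invariance of $\phi^{\flat\rr}$ under a fixed open subgroup of $\GL_{n-1}(O)$. Averaging over these entries and applying Lemma~\ref{lem:poly}, we see that each value of $\Xi_w$ is a polynomial in $\sX$. Hence, on any ball in $b$, the function $\Xi_w$ is a polynomial in $\sX$ with Schwartz coefficients.

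Put $\Xi'_w=-d\Xi_w/d\sX|_{\sX=1}$. Differentiating \eqref{eq:FE} shows that $(\Xi'_\CZ,\Xi'_\CY)$ satisfies \eqref{eq:inhom}. That equation expresses the values for $|b|>1$ through those for $|b|<1$. So both functions have compact support in $v$ and are $O(|b|^{-1}\log|b|)$, hence square integrable. For fixed $(v,t)$, Fourier inversion recovers $a_w(v,t;r)$ from $\Xi_w$ by an integral over any large ball. By Lemma~\ref{lem:poly}, the ball can be chosen independently of $r$. Therefore $\CR\Xi'_w$ is the term $\alpha'$ in $\Delta_w$.

\emph{Conclusion.} The difference of the two solutions satisfies $\vol(\Lambda)\Psi_\CY=\CJ\Psi_\CZ$. By \eqref{eq:RJ}, its image under $\CR$ satisfies the relation in the theorem. By Proposition~\ref{prop:decomp}, this image differs from $(\Delta_\CZ,\Delta_\CY)$ by the contributions of finitely many vertical curves. Those satisfy the same relation by Proposition~\ref{prop:vertical}.\qed

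\section{The proof of the Kudla--Rapoport conjecture}\label{sec:proof}

\subsection{Minimal lattices}
Order the lattices in $\BV$ lexicographically by their invariants, listed increasingly as $a_1\le\dots\le a_n$. Any nonempty set of lattices whose invariants are bounded below has a minimal element.

\begin{lemma}\label{lem:minimal}
Let $e_1,\dots,e_n$ be an orthogonal basis of $M$, with $a_i=\val(e_i,e_i)$ nondecreasing. If $u\notin M$, and $e_1,\dots,e_{n-1},u$ is a basis of a lattice $M'$, then $M'$ is smaller than $M$.
\end{lemma}
\begin{proof}
Write $u=\sum c_je_j$, and let $i$ be minimal with $c_i\notin O$. We may assume that $c_j=0$ for $j<i$. Then $e_1,\dots,e_{i-1}$ split off $M'$ orthogonally. The complement has an inner product of valuation less than $a_i$, namely $(u,e_i)$ if $i<n$ and $(u,u)$ if $i=n$. So the invariants of $M'$ include $a_1,\dots,a_{i-1}$ and a further one less than $a_i$.
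\end{proof}

\subsection{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}
Here $V'=0$ and $\Lambda=L$. Choose $N\ge\lambda_1$ such that $\varpi^N$ kills $\ker\lambda_X$. Let $\mathcal P$ be the finite set of types $\nu$ of lattices in $\BV$ with $\nu_1\le N$. For constants $\beta_\nu$ put
\[
h_\bw(\bu)=\Delta_\bw(\bu)+\sum_{\nu\in\mathcal P}\bigl(-q^{|\lambda|-|\nu|}\bigr)^{b(\bw)}\beta_\nu\,\alpha_{(\bu,\bu)}(0,\phi^\nu_\bw).
\]
By \eqref{eq:haar}, $\alpha_{(\bu,\bu)}(0,\phi^\nu_\bw)/\vol(K_\nu)$ counts the lattices $M'$ of type $\nu$ such that each $u_i$ lies in $M'$ or $M'^\sharp$, according to $w_i$. Only finitely many $M'$ occur for a fixed nondegenerate $\bu^\flat$, and $\widehat\one_{M'}=q^{-|\nu|}\one_{M'^\sharp}$. So the functions $h_\bw$ also satisfy Theorem~\ref{thm:modularity}.

The value $h_{\CZ^n}(\bu)$ depends only on the isometry class of the lattice spanned by $\bu$, and is zero if this lattice is not integral. Solving a triangular system, we choose the $\beta_\nu$ so that $h_{\CZ^n}$ vanishes on all types in $\mathcal P$.

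\emph{Step 1: all $h_\bw$ vanish.} Suppose $h_{\CZ^n}\ne0$. Take a minimal lattice $M$ in its support, with a basis as in Lemma~\ref{lem:minimal}. Then $a_n>N$. By that lemma, the nonzero function $f(u)=h_{\CZ^n}(e_1,\dots,e_{n-1},u)$ is supported on $M$. So $\widehat f$ is invariant under $M^\sharp$.

On the other hand, $\widehat f$ is a multiple of $h_{(\CZ,\dots,\CZ,\CY)}(e_1,\dots,e_{n-1},\cdot)$. Every term of this function vanishes unless $\val(u,u)\ge-N$. So this inequality holds on a whole coset of $M^\sharp$. Polarizing and using $\tr O=O_{F_0}$, we find $(M^\sharp,M^\sharp)\subset\varpi^{-N}O$. This contradicts $a_n>N$.

Thus $h_{\CZ^n}=0$. Changing one weight at a time, Theorem~\ref{thm:modularity} and local constancy give $h_\bw=0$ for all $\bw$.

\emph{Step 2: $\beta_\nu=0$ if $|\nu|>|\lambda|$.} Otherwise take $\nu$ with $\beta_\nu\ne0$ and $|\nu|$ maximal. Let $\bu$ be a basis of the dual of a lattice of type $\nu$. By \eqref{eq:degree}, the divisors $\CY(u_i)$ have no common point. By the Cauchy--Binet formula, the moment matrix of $n$ vectors in $L^\sharp\oplus L_{r,r}$ has determinant of valuation at least $-|\lambda|$. So $\alpha_{(\bu,\bu)}(r,\phi^\lambda_{\CY^n})=0$ for all $r$. Hence $\Delta_{\CY^n}(\bu)=0$. By maximality, the term indexed by $\nu$ is the only nonzero term of $h_{\CY^n}(\bu)$. This contradicts Step 1.

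\emph{Step 3: the remaining constants.} Sum the identity $h_{\CZ^n}=0$ against the $\tP_\mu(x)$. By Proposition~\ref{prop:series},
\[
Z^{-1}\sum_\mu\Int_\lambda(\mu)\tP_\mu=\tP_\lambda\sum_{j\text{ odd}}p_j+\sum_{|\nu|<|\lambda|}(\beta^\lambda_\nu-\beta_\nu)\frac{\vol(K_\nu)}{\vol(K_\lambda)}\tP_\nu ,
\]
where constants that have not been defined are read as zero. By \eqref{eq:degree}, $\Int_\lambda(\mu)=0$ for $|\mu|<|\lambda|$. So the left side has no terms of degree less than $|\lambda|$. It follows that $\beta_\nu=\beta^\lambda_\nu$ for all $\nu$. With Step 1, this proves Theorem~\ref{thm:A}.

We are left with
\[
\sum_\mu\Int_\lambda(\mu)\tP_\mu=\tP_\lambda\cdot Z\sum_{j\text{ odd}}p_j=\tP_\lambda\sum_\kappa\Int_0(\kappa)\tP_\kappa ,
\]
where the second equality is the case $\lambda=0$ of the first. Recall that the coefficient of $\tP_\mu$ in $Z\tP_{\mu'}=A_{\mu'}(1)$ counts overlattices of type $\mu'$. Both formulas of Theorem~\ref{thm:B} now follow from \eqref{eq:hall}.\qed

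\subsection{Proof of Theorem~\ref{thm:C}}
Here $\Lambda$ is self-dual and $\dim V'=n$. Thus $\CY=\CZ$, there is a single function $\Delta$, and every lattice in $\BW$ has odd valuation. We must show that $\Delta=0$.

Suppose $\Delta(\bu)\ne0$. The lattice $L'+\sum Ou_i$ is then integral, so the invariants of its projection $M\subset\BV$ are bounded below. Choose $\bu$ with $M$ minimal. We may assume that $e_i=\bar u_i$ is a basis as in Lemma~\ref{lem:minimal}. The function $u\mapsto\Delta(\bu^\flat,u)$ is supported on $M\oplus V'$ and equals minus its Fourier transform. It is therefore invariant under $M^\sharp$. As it is nonzero, $M^\sharp\subset M$.

Let $k\ge0$ be the number of invariants of $M$ equal to zero. The vectors $e_{n-k+1},\dots,e_n$ lie in $M^\sharp$, and $M/M^\sharp$ needs exactly $n-k$ generators. Put
\[
P=M^\sharp+L'+\sum_{i\le n-k}Ou_i,\qquad P'=P\cap V',\qquad B=P^\sharp/P .
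\]
The lattice $P$ is integral, so $B$ has odd length. Both $P$ and $P^\sharp$ project onto $M$, and dually both meet $\BV$ in $M^\sharp$. Hence $B=(P^\sharp\cap V')/P'$, and
\[
P'^\sharp/P'\simeq P^\sharp/(M^\sharp\oplus P')\simeq M/M^\sharp\oplus B .
\]
The left side is generated by $n$ elements. So $B$, and each of its submodules, is generated by $k$ elements. In particular $k\ge1$.

For $b_1,\dots,b_k\in V'$ put
\[
f(b_1,\dots,b_k)=\Delta(u_1,\dots,u_{n-k},\,e_{n-k+1}+b_1,\dots,e_n+b_k).
\]
This function is not identically zero. Let one of the last $k$ arguments of $\Delta$ vary over $\BW$. Lemma~\ref{lem:minimal} applies to it after a permutation. As above, the resulting function equals minus its Fourier transform and is invariant under $M^\sharp$. By Lemma~\ref{lem:linear} it is then invariant under $P$ and under $O^\times$. So it is supported on $P^\sharp$. Thus $f$ descends to a function on $B^k$. In each variable it is $O^\times$-invariant and equals minus its finite Fourier transform.

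By integrality, $f$ is supported on tuples that span an isotropic submodule of $B$. Taking the Fourier transform in $b_j$, we deduce that $f$ is invariant under $b_j\mapsto b_j+cb_i$, for $c\in O$ and $i\ne j$. So $f$ is $\GL_k(O)$-invariant, and depends only on the span of the $b_i$. M\"obius inversion gives
\[
f=\sum_{H\subset B\text{ isotropic}}c_H\one_{H^k}.
\]
The full Fourier transform of $f$ is $(-1)^kf$. It is also a combination of the functions $\one_{(H^\perp)^k}$ with $H$ isotropic. No such $H^\perp$ is isotropic, because $B$ has odd length. The functions $\one_{H^k}$, for $H$ running over all submodules of $B$, are linearly independent, since every $H$ is generated by $k$ elements. Hence $f=0$, a contradiction.\qed

\end{document}
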